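\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\coreg}{coreg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

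\begin{document}

\title{Log Calabi--Yau pairs up to isogeny}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14E05, 14E30; Secondary 14J32, 14M25.}

\begin{abstract}
An isogeny between log Calabi--Yau pairs is a generically finite correspondence that identifies their volume forms. We show that every log Calabi--Yau pair with standard coefficients is isogenous to the product of its source with a toric pair. The degree of the isogeny is bounded in terms of the dimension and the index. In particular, the volume form of a pair of index one and coregularity zero is $\dlog x_1\wedge\dots\wedge\dlog x_n$ for algebraic functions $x_i$ of bounded degree. Galois covers by log Calabi--Yau pairs do not suffice for such a decomposition: in dimension $n\geq 3$, the alteration complexity of these pairs takes exactly the values $0,2,3,\dots,n$. This answers two questions of Moraga.
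\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A log Calabi--Yau pair $(X,B)$ determines a klt log Calabi--Yau pair $(Z,B_Z)$, called its {\em source}. It is a minimal log canonical center of a dlt modification~\cite{Kol13}, and its dimension is the {\em coregularity} of $(X,B)$. The simplest pairs with a given source are its products with toric pairs. A basic problem is to compare an arbitrary pair with such a product. Surfaces of index one and coregularity zero are crepant birational to toric pairs~\cite{GHK15}. This fails in dimension three, where $X$ may be irrational~\cite{Kal20}. The Beauville--Bogomolov decomposition also fails for log canonical pairs~\cite{BFPT24}.

Several invariants measure this failure. The complexity detects toric pairs~\cite{BMSZ18}, and the birational complexity detects toric models~\cite{MM24}. In~\cite{Mor24a}, Moraga relates the birational complexity to towers of conic fibrations. He then allows Galois covers, which leads to the alteration complexity, and proposes pairs of maximal alteration complexity as the building blocks that remain. In this article, we show that these building blocks exist in every dimension $n\geq 3$. Our main result is that they nevertheless decompose once covers are replaced by correspondences: the source is then the only invariant besides the dimension.

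\subsection{The decomposition theorem}
An {\em isogeny} between log Calabi--Yau pairs $(X,B)$ and $(X',B')$ is a diagram
\[
X\xleftarrow{\ p\ } W\xrightarrow{\ q\ } X'
\]
of generically finite surjective morphisms of normal projective varieties for which the two log pull-backs to $W$ coincide. Its {\em degree} is $\max\{\deg p,\deg q\}$. The common boundary on $W$ may have negative coefficients, as it does for crepant birational maps, which are the isogenies of degree one. In the smooth case, these are the $K$-isocorrespondences of Voisin~\cite{Voi04} and their logarithmic version due to Dedieu~\cite{Ded10}. We write $\TT^r$ for the toric pair $(\pp^1,\{0\}+\{\infty\})^r$.

\begin{theorem}[Decomposition up to isogeny]\label{thm:main}
For every $n$ there is a constant $d(n)$ with the following property. Let $(X,B)$ be a log Calabi--Yau pair of dimension $n$ and index $I$ with standard coefficients. Let $(Z,B_Z)$ be its source and set $r:=n-\dim Z$. Then there is an isogeny of degree at most $Id(n)$ between
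\[
(X,B)\quad\text{and}\quad (Z,B_Z)\times \TT^r.
\]
\end{theorem}

There is no hypothesis on the complexity, on the positivity of $B$, or on the singularities beyond log canonicity. The source is itself an isogeny invariant. Hence, the classification up to isogeny reduces exactly to the klt case.

\begin{corollary}\label{cor:classification}
Two log Calabi--Yau pairs of the same dimension with standard coefficients are isogenous if and only if their sources are isogenous.
\end{corollary}

\subsection{Pairs of coregularity zero}
When the source is a point, the condition on the coefficients is also necessary. We obtain a description of the isogeny class of toric pairs.

\begin{theorem}\label{thm:toric}
A log Calabi--Yau pair $(X,B)$ of dimension $n$ is isogenous to $\TT^n$ if and only if it has coregularity zero and standard coefficients. In this case, there is an isogeny of degree at most $2d(n)$.

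If moreover $(X,B)$ has index one and $\omega$ is its normalized volume form, then
\[
\omega=\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_n}{x_n}
\]
for some elements $x_1,\dots,x_n$ of an extension of $\cc(X)$ of degree at most $d(n)$.
\end{theorem}

Here, normalized means that the residue at a zero-dimensional log canonical center of a dlt modification is $\pm1$. Thus, toric coordinates always exist, provided that they are allowed to be multivalued. The number of values depends only on the dimension.

\subsection{Alteration complexity}
The alteration complexity $c_{\rm alt}(X,B)$ is the least complexity of a log Calabi--Yau model of a Galois cover of $(X,B)$ (see Definition~\ref{def:complexity}). For pairs of index one and coregularity zero, Moraga asked which values it takes, and whether it can equal the dimension~\cite[Questions 6.8 and 6.9]{Mor24a}. We answer both questions.

\begin{theorem}\label{thm:values}
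Let $n\geq 3$. The set of values of $c_{\rm alt}$ on log Calabi--Yau pairs of dimension $n$, index one, and coregularity zero is
\[
\{0,2,3,\dots,n\}.
\]
The birational complexity takes the same set of values. The value $n$ is attained by a pair on a smooth Fano variety none of whose nontrivial Galois covers has a log Calabi--Yau model.
\end{theorem}

In particular, the isogeny of Theorem~\ref{thm:toric} cannot in general be replaced by a Galois cover that has a toric model. For the birational complexity of threefolds, the statement is due to Moraga~\cite{Mor24b}. The discussion after~\cite[Question 6.8]{Mor24a} lists $2$ as the missing value of $c_{\rm alt}$ for threefolds; by Theorem~\ref{thm:values}, the missing value is $1$.

\subsection{Applications}
The following consequences are stated and proved in Section~\ref{sec:proofs}.
\begin{enumerate}
\item For pairs of index one, the coregularity is a lower bound for the complexity measures of~\cite{MM24,Mor24a}. By Corollary~\ref{cor:complexity}, it is the minimum of the fine complexity over the index one pairs of the isogeny class.
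\item By Corollary~\ref{cor:milnor}, a bounded multiple of the volume form of a pair of index one and coregularity zero comes from the Milnor $K$-theory of $\cc(X)$.
\item By Corollary~\ref{cor:volume}, the intrinsic pseudo-volume form of Voisin and Dedieu vanishes generically on every log smooth log Calabi--Yau pair of index one with nonempty boundary.
\end{enumerate}

\subsection{Methods and earlier work}
To prove Theorem~\ref{thm:main}, we deform a free rational curve while confining all but two of its intersection points with $B$ to fixed hypersurfaces of $B$. The Calabi--Yau condition leaves exactly $n-1$ parameters, and the curves still cover $X$. On this family the volume form has only two poles, so it splits off a factor $\dlog z$.

The device of confining residual intersection points to a fixed hypersurface comes from Voisin's construction of self-correspondences of anticanonical divisors~\cite{Voi04}, adapted to pairs in~\cite{Ded10}. Curves meeting the boundary in two points are central in the work of Keel and Yu~\cite{KY23}, where the variety is assumed to contain a torus. To handle singularities, we use the recent preprint of Z.~Xu~\cite{Xu26} on free rational curves in the smooth locus of a Fano variety. The bound on the degree uses Birkar's boundedness theorem~\cite{Bir21}. Neither result is needed for the existence of the isogeny when the pair is log smooth of index one (Remark~\ref{rem:smooth}).

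The examples in Theorem~\ref{thm:values} rely on multiplicity estimates from birational rigidity~\cite{Puk13}. Pukhlikov used estimates of this kind to exclude rationally connected double covers in~\cite{Puk20}. The suggestion to look for such examples on superrigid Fano varieties is made in~\cite{Mor24a}.

\section{Preliminaries}

All varieties are irreducible and defined over $\cc$, unless they arise as generic fibers. A {\em log Calabi--Yau pair} is a projective log canonical pair $(X,B)$, where $B$ is an effective $\qq$-divisor, with $K_X+B\sim_\qq0$. Its {\em index} is the least $I>0$ with $I(K_X+B)\sim0$. The {\em standard coefficients} are $1$ and the numbers $1-\frac1m$ with $m\in\zz_{>0}$. We write $a_E(X,B)$ for the log discrepancy of a prime divisor $E$ over $X$, and $a_E(X)$ if the boundary is zero. We abbreviate log canonical to lc. Inversion of adjunction refers to~\cite{Kaw07}.

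\subsection{Volume forms}
A {\em volume form} of a log Calabi--Yau pair of index $I$ is a rational $I$-canonical form $\omega$ with $\ddiv(\omega)=-IB$. It is unique up to a scalar, and
\[
a_E(X,B)=1+\tfrac1I\ord_E(\omega).
\]
If $p\colon W\to X$ is generically finite and surjective, then the log pull-back of $(X,B)$ has boundary $B_W=-\frac1I\ddiv(p^*\omega)$. If $E'$ is a prime divisor over $W$, then $\ord_{E'}$ restricts to $e\ord_E$ on $\cc(X)$, for a prime divisor $E$ over $X$ and an integer $e\geq1$. The Riemann--Hurwitz formula gives
\begin{equation}\label{eq:RH}
a_{E'}(W,B_W)=e\,a_E(X,B).
\end{equation}

A diagram $X\leftarrow W\to X'$ is an isogeny if and only if suitable powers of the two volume forms become proportional on $W$. This only involves function fields. Two isogenies are composed by taking a dominant component of the fiber product, and the degree of the composition is at most the product of the degrees.

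\begin{definition}
Let $(X,B)$ be a log Calabi--Yau pair of index one with volume form $\omega$. Let $L$ be a finite extension of $\cc(X)$. A {\em log Calabi--Yau model} of $L$ is a normal projective variety $Y$ with function field $L$ such that $B_Y:=-\ddiv_Y(\omega)$ is effective. By~\eqref{eq:RH}, $(Y,B_Y)$ is then a log Calabi--Yau pair of index one.
\end{definition}

\subsection{Sources}
Let $(X,B)$ be a dlt log Calabi--Yau pair. We count $X$ among its lc centers. We recall some facts from~\cite[Sections 4.2, 4.4, and 4.5]{Kol13}. The lc centers are normal, and they are the components of the intersections of components of $\lfloor B\rfloor$. At the generic point of an lc center $S$, the pair is simple normal crossing and $B$ is reduced. Adjunction gives a dlt log Calabi--Yau pair $(S,B_S)$. The iterated residue $\Res_S\omega$, defined up to sign, has divisor $-IB_S$.

The minimal lc centers are $\pp^1$-linked, so they are crepant birational to each other. Any of them is called the {\em source}. If they are points and $I=1$, then their residues agree up to sign. For an lc pair, the source and the coregularity are defined on a dlt modification. The coregularity is zero if and only if, on some smooth model, $\dim X$ lc places meet transversally at a point.

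\begin{lemma}\label{lem:source}
Isogenous log Calabi--Yau pairs have the same coregularity and isogenous sources.
\end{lemma}

\begin{proof}
We may assume that both pairs are dlt and that $W$ is smooth. We may also assume that $B_W$ and the preimages of both boundaries are supported on one simple normal crossing divisor. A {\em stratum} of $W$ is a component of an intersection of components of $B_W^{=1}$, or $W$ itself. Let $r$ be the codimension of the source of $(X,B)$.

Suppose that a stratum $V$ of codimension $j$ dominates an lc center $S\subseteq X$ of codimension $j$. At the generic point of $V$, the equations of the $j$ boundary components through $S$ pull back to units times monomials in the equations of the $j$ components through $V$. If $A$ is the matrix of exponents, then
\begin{equation}\label{eq:res}
\Res_V(p^*\omega)=\pm(\det A)^I\,(p|_V)^*\Res_S\omega.
\end{equation}
The left side is nonzero, so $\det A\neq0$.

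Choose a flag of lc centers $X=S_0\supset\dots\supset S_r$. Set $V_0=W$, and choose successively a prime divisor $V_j\subset V_{j-1}$ dominating $S_j$. By~\eqref{eq:RH}, \eqref{eq:res}, and induction, each $V_j$ is a stratum. Conversely, the image of any stratum is an lc center by~\eqref{eq:RH}, so a stratum has codimension at most $r$. Thus $r$ is the largest codimension of a stratum of $W$, and it is the same for both pairs. A stratum of codimension $r$ maps generically finitely onto a minimal lc center of each pair. By~\eqref{eq:res}, it defines an isogeny between them.
\end{proof}

\subsection{Complexity and units}
We use the definitions of~\cite{Mor24a}, restricted to pairs of index one.

\begin{definition}\label{def:complexity}
Let $(X,B)$ be a log Calabi--Yau pair of dimension $n$ and index one. Let $|B|$ be the number of components of $B$. The {\em complexity} is
\[
c(X,B):=n+\dim_\qq{\rm Cl}(X)_\qq-|B|.
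\]
The {\em fine complexity} $\bar c(X,B)$ is the infimum of $n+\rho-\sum b_i$ over all sums $\sum b_iB_i\leq B$. Here $b_i>0$, the $B_i$ are nonzero effective Weil divisors, and $\rho$ is the dimension of their span in ${\rm Cl}(X)_\qq$.

The {\em birational complexity} $c_{\rm bir}(X,B)$ is the infimum of $c$ over the log Calabi--Yau models of $\cc(X)$. The {\em alteration complexity} $c_{\rm alt}(X,B)$ is the infimum of $c$ over the log Calabi--Yau models of all finite Galois extensions of $\cc(X)$.

A {\em unit} of $(X,B)$ is an element of $\OO(X\setminus B)^*$. We write $u(X,B)$ for the rank of $\OO(X\setminus B)^*/\cc^*$. We write $u_{\rm alt}(X,B)$ for the supremum of $u$ over the log Calabi--Yau models of all finite Galois extensions of $\cc(X)$.
\end{definition}

\begin{lemma}\label{lem:c-u}
We have $c(X,B)\geq\bar c(X,B)=n-u(X,B)$. In particular, $c_{\rm alt}(X,B)\geq n-u_{\rm alt}(X,B)$.
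\end{lemma}

\begin{proof}
The components of $B$ span a subspace of ${\rm Cl}(X)_\qq$ of dimension $|B|-u(X,B)$. Hence $c\geq n-u\geq\bar c$. Given $\sum b_iB_i\leq B$, let $v$ be the dimension of the span of the $B_i$ in the space of $\qq$-divisors. Then $\rho\geq v-u$. There are $v$ components of $B$ whose coefficients are coordinates on this span. Each $B_i$ contains one of them, so $\sum b_i\leq v$. Thus $\bar c\geq n-u$.
\end{proof}

\subsection{Free rational curves}
A nonconstant morphism $f$ from $\pp^1$ to a smooth variety $V$ is {\em free} if $f^*T_V$ is nef.

\begin{theorem}[{\cite[Theorem 1.1]{Xu26}}]\label{thm:xu}
The smooth locus of a klt Fano variety of positive dimension contains a free rational curve.
\end{theorem}

\begin{lemma}\label{lem:bounded}
For every $n$ there are positive integers $a$ and $\delta$ with the following property. Let $V$ be a Fano variety with canonical singularities and $1\leq\dim V\leq n$. Then $|-aK_V|$ embeds $V$ in $\pp^\delta$. In this embedding, $V$ and its anticanonical divisors have degree at most $\delta$, and $V^{\rm sm}$ contains a free rational curve of degree at most $\delta$.
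\end{lemma}

\begin{proof}
These varieties form a bounded family by~\cite[Theorem 1.1]{Bir21}. This gives everything but the last assertion, and shows that the embedded varieties define a subset $\Sigma$ of a Hilbert scheme of finite type. Let $[V]\in\Sigma$. By Theorem~\ref{thm:xu}, there is a free curve in $V^{\rm sm}$. The universal family is flat, hence smooth along $V^{\rm sm}$. So this curve deforms to free curves of the same degree in the smooth loci of all fibers over a neighborhood of $[V]$. Finitely many such neighborhoods cover $\Sigma$, because every subset of a Noetherian space is quasi-compact.
\end{proof}

\subsection{Multiplicities}
We use two standard estimates. The first says that a pair of multiplicity at most one on a smooth variety is canonical. The second is the $4n^2$-inequality~\cite[Chapter 2, Theorem 2.1]{Puk13}.

\begin{lemma}\label{lem:mult}
Let $E$ be an exceptional prime divisor over $X$ with center $Z$. Assume that $X$ is smooth at the generic point of $Z$.
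\begin{enumerate}
\item For an effective divisor $P$, we have $\ord_EP\leq(a_E(X)-1)\mult_ZP$.
\item Assume that $Z$ has codimension at least three. Let $\mathcal M$ be a linear system without fixed components, with general members $M_1$ and $M_2$. If $\ord_E\mathcal M>\mu(a_E(X)-1)$ for some $\mu>0$, then $\mult_Z(M_1\cdot M_2)>4\mu^2$.
\end{enumerate}
\end{lemma}

\section{Cylinders on log Calabi--Yau pairs}

This section splits off one factor $\TT^1$ from a pair of index one with nonempty boundary.

\begin{proposition}\label{prop:cylinder}
For every $\delta$ there is a constant $d_0(\delta)$ with the following property. Let $(X,B)$ be a log Calabi--Yau pair of index one with volume form $\omega$. Let $X\to\overline T$ be a contraction, where $\overline T$ may be a point. Assume that over a dense open subset $T\subseteq\overline T$ there is a closed embedding $X_T\subseteq\pp^\delta\times T$ such that, for general $t\in T$:
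\begin{enumerate}
\item[(i)] the fibers $X_t$ and $B_t$ have degree at most $\delta$, and
\item[(ii)] $X_t^{\rm sm}$ contains a free rational curve of degree at most $\delta$.
\end{enumerate}
Then there are a component $S$ of $B$, a smooth variety $M$, and dominant generically finite morphisms $F\colon M\times\pp^1\to X$ and $\sigma\colon M\to S$ of degree at most $d_0(\delta)$ such that
\begin{equation}\label{eq:split}
F^*\omega=\frac{dz}{z}\wedge\sigma^*\Res_S\omega.
\end{equation}
\end{proposition}

\begin{proof}
Let $n=\dim X$. We shrink $T$ so that it is smooth and affine, $X_T$ and $B_T$ are flat over it, each $X_t$ is normal, each $B_t$ is a reduced anticanonical divisor, and (i) and (ii) hold for all $t$. Let $X^\circ\subseteq X_T$ be the complement of the loci where $X_T\to T$ or $B_T\to T$ is not smooth. Fix $t\in T$ and put $V:=X_t$. The set $V\setminus X^\circ$ has codimension at least two in $V$.

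\medskip
\noindent\textit{Step 1:} We choose a rational curve.

Take a free curve of minimal degree in $V^{\rm sm}$ and let $f\colon\pp^1\to V^{\rm sm}$ be a general deformation of it. It is birational onto its image, since the normalization of the image is again free. It avoids $V\setminus X^\circ$ by~\cite[II.3.7]{Kol96}. It is transversal to $B_t$ by generic smoothness, because the evaluation map of the space of free curves is smooth.

Moreover, $f$ is an immersion (cf.~\cite[II.3.14]{Kol96}). Indeed, write $f^*T_V=\bigoplus\OO(a_i)$. If two of the $a_i$ are positive, then the vanishing of the differential at a given point of $\pp^1$ imposes at least two conditions on the deformations of $f$. So the general one is an immersion. If only one $a_i$ is positive, then the deformations that fix $f(0)$ sweep out a curve, so they are reparametrizations. Then the positive summand is $\OO(2)$, and $df$ is an isomorphism onto it.

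Set $b:=\deg f^*B=-\deg f^*K_V$. The normal bundle $\NN_V:=f^*T_V/T_{\pp^1}$ is nef of degree $b-2$, so $b\geq2$. We choose a coordinate $z$ on $\pp^1$ such that
\[
f^{-1}(B)=\{0,\infty,p_3,\dots,p_b\}\quad\text{and}\quad f(1)\notin B.
\]
Let $S$ be the component of $B$ through $f(0)$.

\medskip
\noindent\textit{Step 2:} We make the normal bundle trivial by modifying it at $p_3,\dots,p_b$.

Let $\mathcal E$ be a nef vector bundle of positive degree on $\pp^1$ and let $p\in\pp^1$. For a general quotient $\mathcal E|_p\to\cc$, the map $H^0(\mathcal E(-1))\to\cc$ is surjective. Hence the kernel $\mathcal E'$ of $\mathcal E\to\cc_p$ satisfies $H^1(\mathcal E'(-1))=0$, that is, it is nef.

Transversality identifies $\NN_V|_{p_i}$ with the tangent space of $B_t$ at $f(p_i)$. A general hyperplane $L_i\subset\pp^\delta$ through $f(p_i)$ cuts a general hyperplane in this space. We apply the previous paragraph successively at $p_3,\dots,p_b$. The resulting subsheaf $\NN_V'\subseteq\NN_V$ is nef of degree zero, hence trivial. If $b=2$, as happens when $V$ is a curve, no modification is made.

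Put $H_i:=B\cap(L_i\times T)$. Near $f(p_i)$, it is smooth over $T$ and has dimension $n-2$. Let $\NN:=f^*T_X/T_{\pp^1}$. Let $\NN'\subseteq\NN$ be the subsheaf of sections whose value at each $p_i$ lies in the image of the tangent space of $H_i$. There is an exact sequence
\[
0\to\NN_V'\to\NN'\to\OO_{\pp^1}^{\oplus\dim T}\to0.
\]
Therefore $\NN'\simeq\OO_{\pp^1}^{\oplus(n-1)}$.

\medskip
\noindent\textit{Step 3:} We construct $M$, $F$, and $\sigma$.

Choose a hyperplane $L_0\subset\pp^\delta$ through $f(1)$ that is transversal to $f$ at $1$. Consider the closed subscheme
\[
M\subseteq{\rm Hom}(\pp^1,X^\circ)\times(\pp^1)^{b-2}
\]
of tuples $(g,q_3,\dots,q_b)$ with
\begin{equation}\label{eq:conditions}
g(0)\in B,\qquad g(\infty)\in B,\qquad g(1)\in L_0\times T,\qquad g(q_i)\in H_i.
\end{equation}
Let $o:=(f,p_3,\dots,p_b)$. Since $f$ is free in $X^\circ$, the ambient scheme is smooth of dimension $(b+n)+(b-2)$ at $o$. Locally, \eqref{eq:conditions} consists of $3+2(b-2)$ equations. Hence $\dim_oM\geq n-1$.

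A tangent vector to $M$ at $o$ gives a section of $f^*T_X$ whose image in $\NN$ lies in $\NN'$. Suppose that this image is zero. Then the section is a vector field on $\pp^1$. By transversality it vanishes at $0$, $1$, and $\infty$, so it is zero. Again by transversality, the points $q_i$ do not move. So $T_oM\to H^0(\NN')$ is injective. As $h^0(\NN')=n-1$, this map is an isomorphism, and $M$ is smooth of dimension $n-1$ at $o$.

We replace $M$ by a smooth irreducible neighborhood of $o$ on which the points $0,\infty,q_3,\dots,q_b$ are distinct and $g(1)\notin B$. Let $F\colon M\times\pp^1\to X^\circ$ be the evaluation map and set $\sigma:=F(\,\cdot\,,0)\colon M\to S$. For $z\notin\{p_3,\dots,p_b\}$, the map $H^0(\NN')\to\NN|_z$ is an isomorphism. Hence $F$ is \'etale at $(o,z)$. Taking $z=0$, we see that $\sigma$ is \'etale at $o$. Both maps are thus dominant and generically finite.

\medskip
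\noindent\textit{Step 4:} We compute $F^*\omega$.

The divisor $F^*B$ contains no fiber of $M\times\pp^1\to M$ and has degree $b$ on the fibers. So it is the reduced sum of the disjoint sections $M\times\{0\}$, $M\times\{\infty\}$, and the graphs $\Gamma_i$ of the $q_i$. The form $F^*\omega$ has at most simple poles along these sections and is regular elsewhere. Its residue along each section is the pull-back of the $(n-1)$-form $\Res_B\omega$.

The section $\Gamma_i$ maps into $H_i$, with image of dimension at most $n-2$. So the residue along $\Gamma_i$ is zero, and $F^*\omega$ has no pole there. Thus $F^*\omega$ is a section of
\[
\Omega^n_{M\times\pp^1}\bigl(M\times\{0\}+M\times\{\infty\}\bigr)\simeq{\rm pr}_M^*\Omega^{n-1}_M.
\]
It follows that $F^*\omega=\frac{dz}{z}\wedge\eta$ for a form $\eta$ on $M$. The residue along $M\times\{0\}$ gives $\eta=\sigma^*\Res_S\omega$. This proves~\eqref{eq:split}.

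\medskip
\noindent\textit{Step 5:} We bound the degrees.

Let $e\leq\delta$ be the degree of $f$. For every $t'\in T$, both $X_{t'}$ and $B_{t'}$ are cut out set-theoretically by forms of degree at most $\delta$. In particular, $b\leq\delta^2$. Since $T$ is affine, every curve parametrized by $M$ lies in a fiber.

Let $x\in X$ be a general point, lying over $t'$. The finite set $F^{-1}(x)$ is open in the set of points
\[
(g,q_3,\dots,q_b,z)\in\pp\bigl(H^0(\pp^1,\OO(e))^{\oplus(\delta+1)}\bigr)\times(\pp^1)^{b-1}
\]
that satisfy the equations expressing $g(\pp^1)\subseteq X_{t'}$, \eqref{eq:conditions}, and $g(z)=x$. The number of variables and the degrees of these equations are bounded in terms of $\delta$. By the refined B\'ezout theorem~\cite[Example 12.3.1]{Ful98}, so is the number of isolated solutions. This bounds $\deg F$. The same argument, with $z=0$ and $x$ general in $S$, bounds $\deg\sigma$.
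\end{proof}

\begin{proposition}\label{prop:step}
For every $n$ there is a constant $d_1(n)$ with the following property. Let $(X,B)$ be a $\qq$-factorial dlt log Calabi--Yau pair of dimension $n$ and index one with $B\neq0$. Then, for some component $S$ of $B$, there is an isogeny of degree at most $d_1(n)$ between $(X,B)$ and $\TT^1\times(S,B_S)$. It identifies $\omega$ with $\dlog z\wedge\Res_S\omega$.
\end{proposition}

\begin{proof}
The variety $X$ has canonical singularities. Indeed, $a_E(X)\geq a_E(X,B)$, and the latter is a nonnegative integer. If it is zero, then $X$ is smooth at the generic point of the center of $E$.

The divisor $K_X\sim-B$ is not pseudo-effective. By~\cite[Corollary 1.3.3]{BCHM10}, a $K_X$-MMP ends with a Mori fiber space $X'\to\overline T$, where $X'$ is canonical. The map $X\dashrightarrow X'$ extracts no divisors. So $X'$ is a log Calabi--Yau model, and the components of its boundary are components of $B$.

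The general fibers and the geometric generic fiber of $X'\to\overline T$ are canonical Fano varieties. By Lemma~\ref{lem:bounded}, the divisor $-aK_{X'}$ gives an embedding over an open subset of $\overline T$ that satisfies the hypotheses of Proposition~\ref{prop:cylinder}. Here $\delta$ depends only on $n$. The isogeny is a normal projective model of $\pp^1\times M$ on which $F$ and ${\rm id}\times\sigma$ induce morphisms to $X$ and to $\pp^1\times S$.
\end{proof}

\begin{remark}\label{rem:smooth}
Suppose that $(X,B)$ is log smooth of index one and $B\neq0$. Then $X$ is uniruled by the theorem of Miyaoka and Mori, so it contains a free rational curve. Proposition~\ref{prop:cylinder} applies with $T$ a point and $\delta$ large, and $(S,B_S)$ is again log smooth. This gives the isogeny of Theorem~\ref{thm:main}, without the bound on its degree, independently of~\cite{Xu26} and~\cite{Bir21}.
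\end{remark}

\section{Galois covers of log Calabi--Yau pairs}

Throughout this section, log Calabi--Yau pairs have index one.

\subsection{Units and adjunction}
The next statements concern the toric part of the quasi-Albanese map. See~\cite{Mor24b,Zhu26} for related structure results.

\begin{lemma}\label{lem:units}
Let $(X,B)$ be a dlt log Calabi--Yau pair and $S$ a component of $B$. Let $h$ be a unit with $\ord_Sh=0$. Then $h|_S$ is a unit of $(S,B_S)$. If $h|_S$ is constant, then so is $h$.
\end{lemma}

\begin{proof}
The function $h$ is invertible outside $B-S$, which meets $S$ inside $B_S$. This proves the first assertion.

Suppose that $h$ is nonconstant and $h|_S=1$. Let $Y$ be the normalized graph of $h\colon X\dashrightarrow\pp^1$. The center of an exceptional divisor of $Y\to X$ has codimension two, and it lies on both the zero divisor and the polar divisor of $h$. So it is an lc center. At its generic point, $h$ is a unit times $x^iy^{-j}$, where $B=\{xy=0\}$. There, $Y$ is the normalized blow-up of $(x^i,y^j)$, so the exceptional divisor is an lc place. Thus $Y$ is a log Calabi--Yau model.

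Let $Y\to C$ be the Stein factorization of $h$. The canonical bundle formula gives $K_C+B_C+M_C\sim_\qq0$ with $B_C\geq0$ and $\deg M_C\geq0$ (see~\cite{FG14}). The divisor $B_Y$ has components over $0$, $1$, and $\infty$. Hence $\deg B_C\geq3$, which is a contradiction.
\end{proof}

\begin{corollary}\label{cor:units}
Let $(X,B)$ be a log Calabi--Yau pair of dimension $n$.
\begin{enumerate}
\item Let $E$ be an lc place. Then $E$ is birational to a log Calabi--Yau pair $(S,B_S)$ with volume form $\Res_E\omega$, the same coregularity as $(X,B)$, and $u(S,B_S)\geq u(X,B)-1$.
\item We have $u(X,B)\leq n-\coreg(X,B)$. If $h_1,\dots,h_j$ are units that are multiplicatively independent modulo $\cc^*$, then $\dlog h_1\wedge\dots\wedge\dlog h_j\neq0$.
\item We have $u_{\rm alt}((X,B)\times\TT^1)\leq u_{\rm alt}(X,B)+1$.
\end{enumerate}
\end{corollary}

\begin{proof}
Units remain units on a dlt modification. For (1), take a dlt modification that contains $E$ as a divisor~\cite[Section 1.4]{Kol13} and apply Lemma~\ref{lem:units}.

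For (2), assume that the pair is dlt. Let $y_1,\dots,y_r$ be the local equations of the components of $B$ through a minimal lc center $Z$. At the generic point of $Z$, a unit $h$ is an invertible function times a monomial in the $y_i$. Suppose that this monomial is trivial. Then $h$ restricts to a unit of $Z$, which is constant because $B_Z=0$. Applying Lemma~\ref{lem:units} along a flag of lc centers, we see that $h$ is constant. So the exponent vectors of $h_1,\dots,h_j$ are linearly independent in $\zz^r$. Both assertions follow.

For (3), let $Y$ be a log Calabi--Yau model of a Galois extension of $\cc(X\times\pp^1)$. Let $E$ be a divisor over $Y$ that lies over $X\times\{0\}$. It is an lc place, the extension $\cc(E)/\cc(X)$ is Galois, and the residue along $E$ is a constant multiple of $\omega$. Now apply (1) to $Y$ and $E$.
\end{proof}

\begin{proposition}\label{prop:gap}
Let $(X,B)$ be a log Calabi--Yau pair of dimension $n$ and coregularity zero. If $u(X,B)\geq n-1$, then $(X,B)$ is crepant birational to $\TT^n$.
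\end{proposition}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Assume that the pair is dlt. By Corollary~\ref{cor:units}(2), there is a nonzero logarithmic $(n-1)$-form on the log smooth locus of $(X,B)$. It is the contraction of $\omega$ with a nonzero vector field tangent to $B$. This vector field extends to $X$ by normality. Hence $G:={\rm Aut}^0(X,B)$ has positive dimension.

The group $G$ fixes each zero-dimensional lc center. So it is a linear algebraic group, and it preserves $\omega$ because it preserves the residue at such a point. Let $H\leq G$ be a subgroup isomorphic to $\mathbb G_a$ or $\mathbb G_m$. By Rosenlicht's cross-section theorem, $X$ is equivariantly birational to $H\times Y$ for some variety $Y$. Then $\omega$ is $dz\wedge\eta$ or $\dlog z\wedge\eta$, respectively, for a form $\eta$ on $Y$. The first form has a double pole along $z=\infty$, which contradicts log canonicity. In the second case, $\{0\}\times Y$ is an lc place with residue $\eta$. By Corollary~\ref{cor:units}(1) and induction, $Y$ is birational to a torus on which $\eta$ is an invariant form.
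\end{proof}

\subsection{Persistent divisors}
A log Calabi--Yau model may contain many exceptional divisors of log discrepancy one. The following condition takes all of them into account.

\begin{definition}
Let $(X,B)$ be a log Calabi--Yau pair. A prime divisor $P\not\subset B$ on $X$ is {\em persistent} if there is a nonconstant $g\in\cc(X)$ such that $\ord_Eg\leq0$ for every prime divisor $E\neq P$ over $X$ with $a_E(X,B)\leq1$.
\end{definition}

\begin{lemma}\label{lem:persistent}
Let $P$ be persistent. Let $Y$ be a log Calabi--Yau model of a finite Galois extension $L$ of $\cc(X)$. Then $L$ is unramified at $P$, and $Y\setminus B_Y$ contains a divisor lying over $P$.
\end{lemma}

\begin{proof}
The function $g$ vanishes along some prime divisor $E'\subset Y$. We have $a_{E'}(Y,B_Y)\leq1$. By~\eqref{eq:RH}, $E'$ lies over a divisor $E$ with $a_E(X,B)\leq1$ and $\ord_Eg>0$. Hence $E=P$. Since $a_P(X,B)=1$, formula~\eqref{eq:RH} gives $e=1$ and $a_{E'}(Y,B_Y)=1$. As $L$ is Galois, all divisors over $P$ are unramified.
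\end{proof}

In the two constructions below, $B$ is Cartier and $U:=X\setminus B$ is smooth. Let $E$ be exceptional over $X$ with $a_E(X,B)\leq1$. Then its center lies in $B$, and
\begin{equation}\label{eq:small}
a_E(X)-1\leq\ord_EB.
\end{equation}
For a suitable integer $m$ depending on $P$, we will prove that every such $E$ satisfies
\begin{equation}\label{eq:goal}
\ord_EP\leq m\ord_EB.
\end{equation}
By Lemma~\ref{lem:mult}(1) and~\eqref{eq:small}, this holds whenever $X$ is smooth and $P$ has multiplicity at most $m$ at the generic point of the center of $E$.

\subsection{Double spaces}
Let $n\geq3$. Set
\[
\Pi:=x_1\cdots x_{n-1}\quad\text{and}\quad f:=x_n^2\Pi^2+x_1^{2n}+\dots+x_{n-1}^{2n}.
\]
Let $h(x_0,\dots,x_n)$ be a general form of degree $2n-1$. We consider the double cover of $\pp^n$ and the divisor
\begin{equation}\label{eq:double}
X:=\{w^2=f+x_0h\}\subset\pp(1^{n+1},n),\qquad B:=\{x_0=0\}.
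\end{equation}

\begin{proposition}\label{prop:double}
The variety $X$ in~\eqref{eq:double} is a smooth Fano variety, and $(X,B)$ is a log Calabi--Yau pair of index one and coregularity zero. No nontrivial Galois extension of $\cc(X)$ has a log Calabi--Yau model. Moreover, $c(X,B)=n$ and $u_{\rm alt}(X,B)=0$.
\end{proposition}

\begin{proof}
\textit{Step 1:} We describe the pair.

The form $f$ is irreducible, as one sees by regarding it as a quadratic polynomial in $x_n$. At a singular point of $\{f=0\}\subset\pp^{n-1}$, the derivative in $x_n$ gives $x_n\Pi=0$. The other derivatives then give $x_1=\dots=x_{n-1}=0$. So $B$ is irreducible with a single singular point $o$. By Bertini's theorem and $h(o)\neq0$, the variety $X$ is smooth. Let $H$ be the pull-back of the hyperplane class. Then $-K_X\sim H\sim B$ and $H^n=2$. By the Lefschetz theorem, ${\rm Pic}(X)=\zz H$.

In the chart $x_n=1$, the functions $y:=w-\Pi$ and $x_1,\dots,x_{n-1}$ are local coordinates of $X$ at $o$. In these coordinates, $B$ has equation
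\[
2yx_1\cdots x_{n-1}+y^2-x_1^{2n}-\dots-x_{n-1}^{2n}=0.
\]
For all weights close to $(n,1,\dots,1)$, the term of lowest weight is the first one. Thus $B$ degenerates to a normal crossing divisor, and $(X,B)$ is lc at $o$ by semicontinuity of the lc threshold. All monomial valuations with such weights have log discrepancy zero. They fill an open cone of dimension $n$, so the coregularity is zero. Finally, $c(X,B)=n+1-1=n$.

\medskip
\noindent\textit{Step 2:} Every prime divisor $P\neq B$ is persistent.

Write $P-mB=\ddiv(g)$. It suffices to prove~\eqref{eq:goal}. Let $Z\subset B$ be the center of $E$.

Suppose that $Z$ has codimension at least three and that~\eqref{eq:goal} fails. The pencil $\mathcal M$ spanned by $P$ and $mB$ has no fixed components, and
\[
\ord_E\mathcal M=m\ord_EB\geq m(a_E(X)-1).
\]
Lemma~\ref{lem:mult}(2), applied to every $\mu<m$, gives $\mult_Z(M_1\cdot M_2)\geq4m^2$. Since $|H|$ defines a finite morphism, the multiplicity of an effective cycle at a point is at most its $H$-degree. The cycle $M_1\cdot M_2$ has degree $2m^2$, which is a contradiction.

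Suppose that $Z$ has codimension two. We show that $\mult_ZP\leq m$. The cycle $P\cdot B$ has degree $2m$, so we may assume that $Z$ has degree one. Then $Z$ maps isomorphically onto a linear subspace of $\{x_0=0\}$. As $f$ is irreducible, this subspace is not contained in the branch divisor. Cut with a general $\pp^3\subseteq\pp^n$. The subspace becomes a line $\{l_1=l_2=0\}$. The branch surface is smooth, with equation $q^2+l_1r_1+l_2r_2=0$, where $q$ has degree $n$ and is nonzero on the line. By smoothness, $q$, $r_1$, and $r_2$ have no common zero on the line. Hence the preimage $\Sigma\subset X$ of a general plane through the line is a smooth surface, and it is not contained in $P$.

On $\Sigma$, the preimage of the line is $C+C'\sim H$ with $C\subseteq Z$. We have $C\cdot C'=n$ and $C^2=C'^2=1-n$. Write $P|_\Sigma=aC+a'C'+R$, where $R\geq0$ contains neither curve. Then
\[
0\leq R\cdot C'+(n-1)R\cdot H=(2n-1)(m-a).
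\]
Thus $\mult_ZP\leq a\leq m$.

\medskip
\noindent\textit{Step 3:} We determine the covers and their units.

Let $L/\cc(X)$ be a Galois extension, with group $G$, that has a log Calabi--Yau model $Y$. Let $\pi\colon X'\to X$ be the normalization of $X$ in $L$. By Lemma~\ref{lem:persistent} and purity, $\pi$ is \'etale over $U$.

Let $\Sigma$ now be a surface cut out by general members of $|H|$. The curve $B\cap\Sigma$ is smooth, and $\pi^{-1}(\Sigma)$ is normal and irreducible. The reduced preimage of $B\cap\Sigma$ is smooth by Abhyankar's lemma. It is connected because it supports an ample divisor. Hence $\pi^{-1}(B)$ is irreducible, and its inertia group $G_0$ is a cyclic normal subgroup of $G$. The cover $X'/G_0\to X$ is \'etale. It is trivial, because a smooth Fano variety is simply connected. So $G$ is cyclic. Since ${\rm Pic}(U)=0$ and $\OO(U)^*=\cc^*$, Kummer theory shows that $G$ is trivial.

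By Lemma~\ref{lem:persistent}, every prime divisor of $U$ appears on $Y\setminus B_Y$. So a unit of $(Y,B_Y)$ is invertible on $U$, hence constant.
\end{proof}

\subsection{Del Pezzo fibrations}
Let $k\geq2$. Consider the $\pp(1,1,2,3)$-bundle over $\pp^1$ whose Cox coordinates have the bidegrees
\[
\begin{array}{cccccc}
t_0&t_1&s&z&x&y\\ \hline
0&0&1&1&2&3\\
1&1&-k&0&0&0
\end{array}
\]
and put $t=t_1/t_0$. Given forms $\alpha,\beta,\gamma$ in $t_0,t_1$ of degrees $k,2k,6k$, we define
\begin{equation}\label{eq:dp}
X:=\{y^2=x^3+x^2z^2+\alpha z^5s+\beta z^4s^2+\gamma s^6\}.
\end{equation}
Let $X_t$ denote the fibers over $\pp^1$. Set $S:=\{s=0\}$ and $B:=S+X_0+X_\infty$. We say that $X$ is {\em admissible} if:
\begin{enumerate}
\item[(a)] the forms $\alpha$ and $\beta$ have no common zero,
\item[(b)] the forms $\beta$ and $\gamma$ vanish at $t=1$, and
\item[(c)] the varieties $X_0$, $X_\infty$, and $U=X\setminus B$ are smooth.
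\end{enumerate}
These conditions are preserved by the base changes $t\mapsto t^j$ with $j\geq1$.

\begin{proposition}\label{prop:dp}
Admissible threefolds exist. If $X$ is admissible, then $(X,B)$ is a log Calabi--Yau pair of index one and coregularity zero with $c(X,B)=2$ and $u_{\rm alt}(X,B)=1$.
\end{proposition}

\begin{proof}
\textit{Step 1:} We prove existence and describe the pair.

The threefold $X$ lies in the smooth locus of the bundle. We have $S=N\times\pp^1$, where $N=\{y^2=x^3+x^2z^2\}$ is an irreducible curve with one node. On each fiber, $N$ is an ample anticanonical Cartier divisor with $N^2=1$. The fiber $X_t$ is smooth along $N$ if $\alpha(t)\neq0$. Otherwise, by (a), its only singularity on $N$ is an $A_1$ point at the node. Since $N$ is ample, every fiber has isolated singularities, so it is normal and irreducible. By (b), the only singular point of $X_1$ is $x=y=z=0$, and it has type $E_8$.

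Choose $\beta$ vanishing at $1$, and choose $\alpha$ coprime to $\beta$ and nonzero at $0$ and $\infty$. Take $\gamma$ general among the forms vanishing at $1$. Bertini's theorem gives (c) away from $X_1$. The threefold is smooth at the $E_8$ point because $\gamma$ has a simple zero at $1$. This proves existence.

Let $X$ be admissible. Adjunction gives $K_X+B\sim0$. Each pair $(X_t,N)$ is lc near $N$. By inversion of adjunction,
\begin{equation}\label{eq:lc}
(X,S+X_t)\text{ is lc near }S\cap X_t\text{ for every }t.
\end{equation}
Together with (c), this shows that $(X,B)$ is lc. Three branches of $B$ cross normally at the node of $N\subset X_0$, so the coregularity is zero.

Let $K:=\cc(t)$ and let $X_K$ be the generic fiber, a smooth del Pezzo surface of degree one. We claim that ${\rm Pic}(X_K)=\zz N$. A class $D$ with $D\cdot N=0$ extends to a line bundle near $X_1$, because $X$ is smooth along $X_1$. The Picard rank of $X_1$ is $9-8=1$, so $D|_{X_1}$ is numerically trivial. Thus $D^2=0$, and $D=0$ by the Hodge index theorem. Since $N^2=1$, the claim follows. All fibers are integral, so ${\rm Cl}(X)=\zz S\oplus\zz X_0$. In particular, all divisors on $X$ are Cartier, and $c(X,B)=3+2-3=2$.

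\medskip
\noindent\textit{Step 2:} Every prime divisor $P\neq S$ that dominates $\pp^1$ is persistent.

Write $P\sim mS+lX_0$ with $m\geq1$. The degree of $P$ on a general curve $\{{\rm pt}\}\times\pp^1\subset S$ is $l-km\geq0$. So $l\geq2m$, and there is a function $g$ with
\[
\ddiv(g)=P-mB-(l-2m)X_0.
\]
Again it suffices to prove~\eqref{eq:goal}. Let $Z\subset B$ be the center of $E$.

If $Z$ is a curve in $S$ that dominates $\pp^1$, then $\mult_ZP\leq P\cdot N=m$, where $N$ is taken in a general fiber. If $Z\not\subset S$, then $Z$ lies in $X_0$ or $X_\infty$, and both $X$ and $B$ are smooth at its generic point. Since $a_E(X,B)\leq1$, the center $Z$ is a curve. The restriction of $P$ to the fiber has degree $m$, so $\mult_ZP\leq m$. In both cases~\eqref{eq:goal} holds.

It remains to treat $Z\subseteq S\cap X_t$. We claim that $(X_t,\frac1mP|_{X_t})$ is lc near $N$. The argument is a standard one for del Pezzo surfaces of degree one (cf.~\cite{Che08}). The divisor $\frac1mP|_{X_t}$ is either $N$, or a convex combination of $N$ and an effective divisor $R$ that does not contain $N$ and satisfies $R\cdot N=1$. So it is enough to show that $(X_t,R)$ is lc near $N$. At a smooth point of $X_t$ on $N$, the multiplicity of $R$ is at most one. At an $A_1$ point, take the minimal resolution, with exceptional curve $C$. Write the pull-backs of $N$ and $R$ as $N'+C$ and $R'+aC$. Then $0\leq R'\cdot N'=1-2a$, so $R'\cdot C=2a\leq1$. By inversion of adjunction, the boundary $R'+C$ is lc near $C$. Hence so is $R'+aC$, and the claim follows.

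By inversion of adjunction, $(X,X_t+\frac1mP)$ is lc near $S\cap X_t$. Using~\eqref{eq:small}, we get
\[
\tfrac1m\ord_EP\leq a_E(X)-\ord_EX_t\leq a_E(X)-1\leq\ord_EB.
\]

\medskip
\noindent\textit{Step 3:} We determine the covers and their units.

Let $L/\cc(X)$ be a Galois extension with a log Calabi--Yau model $Y$. By Lemma~\ref{lem:persistent} and purity, it defines an \'etale cover of $U_K$. The surface $U_{\overline K}$ contains an open torus by~\cite[Proposition 1.3]{GHK15}, so its algebraic fundamental group is abelian. Its units are constant, and its Picard group ${\rm Pic}(X_{\overline K})/\zz N$ is torsion-free. So it is simply connected. Therefore $L=\cc(X)\otimes_KK'$ for a Galois extension $K'/K$.

Let $\lambda\in\cc^*$. Choose a prime divisor $E'\subset Y$ along which $t-\lambda$ vanishes, and let $E$ be the corresponding divisor over $X$. Then $a_E(X,B)\leq1$, so either $E=X_\lambda$ or its center lies in $S$. In both cases $\ord_E(t-\lambda)\leq a_E(X,B)$, using~\eqref{eq:lc} in the second. By~\eqref{eq:RH},
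\[
\ord_{E'}(t-\lambda)\leq a_{E'}(Y,B_Y)\leq1.
\]
Hence the Galois extension $K'/K$ is unramified over $\lambda$. It follows that $K'=\cc(t^{1/j})$ for some $j$. After this base change, we may assume that $L=\cc(X)$.

By Lemma~\ref{lem:persistent}, a unit of $(Y,B_Y)$ is invertible on $U_K$, so it belongs to $K$. Corollary~\ref{cor:units}(2) gives $u(Y,B_Y)\leq1$. Since $t$ is a unit of $(X,B)$, we conclude that $u_{\rm alt}(X,B)=1$.
\end{proof}

\section{Proof of the theorems}\label{sec:proofs}

\subsection{Decomposition up to isogeny}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $d(0):=1$ and $d(n):=d_1(n)d(n-1)$. We may assume that $(X,B)$ is $\qq$-factorial and dlt.

First, let $I=1$. We argue by induction on $n$. If $B=0$, then $X$ is its own source. Otherwise, Proposition~\ref{prop:step} gives an isogeny of degree at most $d_1(n)$ with $\TT^1\times(S,B_S)$. The pair $(S,B_S)$ has index one, and its minimal lc centers are minimal lc centers of $(X,B)$. By induction, it has an isogeny of degree at most $d(n-1)$ with $\TT^{r-1}\times(Z,B_Z)$. We multiply this isogeny by $\TT^1$ and compose. The result has degree at most $d(n)$. By construction, it satisfies
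\begin{equation}\label{eq:exact}
p^*\omega=\pm\,q^*\bigl(\dlog z_1\wedge\dots\wedge\dlog z_r\wedge\Res_Z\omega\bigr).
\end{equation}

Now let $I$ be arbitrary. Let $\pi\colon\widetilde X\to X$ be the cyclic cover obtained by extracting an $I$-th root $\widetilde\omega$ of $\omega$. Its ramification index is $m$ over a component of $B$ of coefficient $1-\frac1m$, and it is unramified over all other prime divisors. By~\eqref{eq:RH}, the log pull-back $(\widetilde X,\widetilde B)$ is a log Calabi--Yau pair of index one.

The lc centers of $(\widetilde X,\widetilde B)$ map onto lc centers of $(X,B)$, and $\pi$ is \'etale over the generic points of the latter. So $(\widetilde X,\widetilde B)$ is dlt, and a component $\widetilde Z$ of $\pi^{-1}(Z)$ dominating $Z$ is a minimal lc center. The form $\Res_Z\omega$ pulls back to $\pm(\Res_{\widetilde Z}\widetilde\omega)^{\otimes I}$. Thus both $\widetilde X\to X$ and $\widetilde Z\to Z$ are isogenies of degree at most $I$. Composing them with the two legs of the isogeny for $(\widetilde X,\widetilde B)$ finishes the proof.
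\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classification}]
One implication is Lemma~\ref{lem:source}. The other follows from Theorem~\ref{thm:main} by composing isogenies.
\end{proof}

\subsection{Pairs of coregularity zero}

\begin{proof}[Proof of Theorem~\ref{thm:toric}]
A pair of coregularity zero with standard coefficients is isogenous to $\TT^n$ by Theorem~\ref{thm:main}.

Conversely, let $W$ be an isogeny between $(X,B)$ and $\TT^n$. By Lemma~\ref{lem:source}, the coregularity is zero. We may assume that $\cc(W)/\cc(X)$ is Galois, with group $G$. Set $\theta:=q^*(\dlog z_1\wedge\dots\wedge\dlog z_n)$. Since $\theta^{\otimes I}$ is proportional to $p^*\omega$, each $g\in G$ multiplies $\theta$ by a root of unity $\chi(g)$. Both $\theta$ and $g^*\theta$ are wedge products of logarithmic differentials of functions. Hence their iterated residues along any complete flag on a smooth model of $W$ are integers. By the proof of Lemma~\ref{lem:source}, some such residue of $\theta$ is nonzero. So $\chi(g)$ is rational, that is, $\chi(g)=\pm1$.

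Therefore $\theta^{\otimes2}$ descends to a bicanonical form on $X$ with divisor $-2B$. The coefficients of $B$ thus lie in $\{\frac12,1\}$, and $I\leq2$ (compare~\cite{FMM22}). Theorem~\ref{thm:main} now gives the bound $2d(n)$. The last assertion is~\eqref{eq:exact}, where the sign is removed by inverting one coordinate.
\end{proof}

\subsection{Values of the alteration complexity}

\begin{proof}[Proof of Theorem~\ref{thm:values}]
For pairs of index one, both invariants are integers or infinite. They are nonnegative by Lemma~\ref{lem:c-u} and Corollary~\ref{cor:units}(2). Mauri and Moraga proved that a pair of index one and coregularity zero has $c_{\rm bir}\leq n$ (see~\cite{MM24} and~\cite[Section 5]{Mor24a}). Hence $0\leq c_{\rm alt}\leq c_{\rm bir}\leq n$.

Let $(Y,B_Y)$ be a log Calabi--Yau model of a Galois extension of $\cc(X)$ with $c(Y,B_Y)\leq1$. It has coregularity zero by Lemma~\ref{lem:source}, and $u(Y,B_Y)\geq n-1$ by Lemma~\ref{lem:c-u}. By Proposition~\ref{prop:gap}, the same extension has a model of complexity zero. So neither invariant takes the value $1$.

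The pair $\TT^n$ gives the value $0$. For $3\leq j\leq n$, take the product of $\TT^{n-j}$ with the $j$-dimensional pair of Proposition~\ref{prop:double}. For $j=2$, take the product of $\TT^{n-3}$ with the pair of Proposition~\ref{prop:dp}. A factor $\TT^1$ does not change the complexity, so $c=j$ in both cases. By Corollary~\ref{cor:units}(3), we have $u_{\rm alt}\leq n-j$. Lemma~\ref{lem:c-u} gives
\[
j\leq c_{\rm alt}\leq c_{\rm bir}\leq c=j.
\]
The last assertion of the theorem is part of Proposition~\ref{prop:double}.
\end{proof}

\subsection{Applications}

\begin{corollary}\label{cor:complexity}
Let $(X,B)$ be a log Calabi--Yau pair of index one. Then $\coreg(X,B)$ is the minimum of $\bar c(X',B')$ over the log Calabi--Yau pairs $(X',B')$ of index one that are isogenous to $(X,B)$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:c-u}, Corollary~\ref{cor:units}(2), and Lemma~\ref{lem:source}, we have $\bar c(X',B')\geq\coreg(X,B)$. The product in Theorem~\ref{thm:main} has $r$ independent units, so it achieves equality.
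\end{proof}

\begin{corollary}\label{cor:milnor}
Let $(X,B)$ be a log Calabi--Yau pair of dimension $n$, index one, and coregularity zero, with normalized volume form $\omega$. There are an integer $1\leq m\leq d(n)$ and a class $\xi\in K_n^M(\cc(X))$ with $\dlog\xi=m\omega$. In particular, the periods of $\omega$ on some dense Zariski open subset of $X$ lie in $\frac1m(2\pi i)^n\zz$.
\end{corollary}

\begin{proof}
Let $L$ and $x_1,\dots,x_n\in L$ be given by Theorem~\ref{thm:toric}, and set $m:=[L:\cc(X)]$. Let $\xi$ be the norm of the symbol $\{x_1,\dots,x_n\}$. In a Galois closure, $\xi$ becomes the sum of the $m$ conjugates of this symbol. Each of them has logarithmic differential $\omega$. For the periods, restrict to a smooth open subset on which all functions in an expression of $\xi$ are invertible.
\end{proof}

Dedieu attaches a pseudo-volume form $\Phi_{X,B}$ to a complex manifold with a normal crossing divisor whose positive part is reduced. It commutes with log pull-back under proper generically finite morphisms between such pairs~\cite[Theorem 1]{Ded10}. He proves that it vanishes for certain log Calabi--Yau hypersurfaces in rationally connected varieties, in support of the logarithmic Kobayashi conjecture.

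\begin{corollary}\label{cor:volume}
Let $(X,B)$ be a log smooth log Calabi--Yau pair of index one with $B\neq0$. Then $\Phi_{X,B}$ vanishes on a dense Zariski open subset of $X$.
\end{corollary}

\begin{proof}
The source $Z$ is smooth and $r\geq1$. On the interior of $Z\times\TT^r$, write the pseudo-volume form as $\phi\,|\omega'|^2$, where $\omega'$ is the volume form. Functoriality under the torus action shows that $\phi$ is a function on $Z$. Functoriality under $z_1\mapsto z_1^2$ then gives $\phi=4\phi$, so $\phi=0$. We transport this vanishing to $X$ through a log resolution of the isogeny of Theorem~\ref{thm:main}.
\end{proof}

\section{Examples and Questions}

\begin{example}
Let $E\subset\pp^2$ be a smooth cubic. In Proposition~\ref{prop:cylinder}, the curve is a line and $H_3$ is a point $e\in E$. The variety $M$ parametrizes lines through $e$ with an ordering of the two other points on $E$, so it is birational to $E$. We obtain a crepant map $E\times\TT^1\dashrightarrow(\pp^2,E)$ of degree two. In this case, the isogeny is a Galois cover by a log Calabi--Yau pair. By Proposition~\ref{prop:double}, this cannot be arranged in general.
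\end{example}

\begin{example}
Let $p_1,p_2,p_3\in\cc$ be distinct. The log Calabi--Yau pair $(\pp^1,\{\infty\}+\frac13(p_1+p_2+p_3))$ has a point as its source. By Theorem~\ref{thm:toric}, it is not isogenous to $\TT^1$. So the hypothesis on the coefficients in Theorem~\ref{thm:main} cannot be removed.
\end{example}

Our results do not decide whether the isogeny can be chosen to be a rational map that is not Galois. Lemma~\ref{lem:persistent} gives no information on the ramification of such a map, since a branch divisor may also have unramified preimages.

\begin{question}
Let $(X,B)$ be a log Calabi--Yau pair of dimension $n$, index one, and coregularity zero. Is there a dominant rational map $\mathbb G_m^n\dashrightarrow X$ that pulls back the volume form to an invariant form?
\end{question}

A positive answer would imply that the double spaces~\eqref{eq:double} are unirational.

\begin{question}
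What is the optimal constant $d(n)$ in Theorem~\ref{thm:toric}? Our proof gives no explicit value.
\end{question}

\begin{thebibliography}{BCHM10}

\bibitem[BCHM10]{BCHM10} C.~Birkar, P.~Cascini, C.~D.~Hacon, and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[BFPT24]{BFPT24} F.~Bernasconi, S.~Filipazzi, Zs.~Patakfalvi, and N.~Tsakanikas, \emph{A strong counterexample to the log canonical Beauville--Bogomolov decomposition}, preprint, 2024.

\bibitem[Bir21]{Bir21} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021).

\bibitem[BMSZ18]{BMSZ18} M.~V.~Brown, J.~McKernan, R.~Svaldi, and H.~R.~Zong, \emph{A geometric characterization of toric varieties}, Duke Math. J. 167 (2018).

\bibitem[Che08]{Che08} I.~Cheltsov, \emph{Log canonical thresholds of del Pezzo surfaces}, Geom. Funct. Anal. 18 (2008).

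\bibitem[Ded10]{Ded10} T.~Dedieu, \emph{Intrinsic pseudo-volume forms for logarithmic pairs}, Bull. Soc. Math. France 138 (2010); arXiv:0804.4811.

\bibitem[FG14]{FG14} O.~Fujino and Y.~Gongyo, \emph{On the moduli b-divisors of lc-trivial fibrations}, Ann. Inst. Fourier 64 (2014).

\bibitem[FMM22]{FMM22} S.~Filipazzi, M.~Mauri, and J.~Moraga, \emph{Index of coregularity zero log Calabi--Yau pairs}, preprint, 2022.

\bibitem[Ful98]{Ful98} W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[GHK15]{GHK15} M.~Gross, P.~Hacking, and S.~Keel, \emph{Mirror symmetry for log Calabi--Yau surfaces I}, Publ. Math. IH\'ES 122 (2015).

\bibitem[Kal20]{Kal20} A.-S.~Kaloghiros, \emph{Some examples of Calabi--Yau pairs with maximal intersection and no toric model}, in Birational geometry and moduli spaces, Springer INdAM Ser. 39, 2020.

\bibitem[Kaw07]{Kaw07} M.~Kawakita, \emph{Inversion of adjunction on log canonicity}, Invent. Math. 167 (2007).

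\bibitem[Kol96]{Kol96} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Kol13]{Kol13} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Tracts in Math. 200, 2013.

\bibitem[KY23]{KY23} S.~Keel and T.~Y.~Yu, \emph{The Frobenius structure theorem for affine log Calabi--Yau varieties containing a torus}, Ann. of Math. 198 (2023).

\bibitem[MM24]{MM24} M.~Mauri and J.~Moraga, \emph{Birational complexity and dual complexes}, preprint, 2024.

\bibitem[Mor24a]{Mor24a} J.~Moraga, \emph{Birational complexity and conic fibrations}, arXiv preprint, March 2024.

\bibitem[Mor24b]{Mor24b} J.~Moraga, \emph{Birational complexity of log Calabi--Yau $3$-folds}, arXiv:2405.18516.

\bibitem[Puk13]{Puk13} A.~Pukhlikov, \emph{Birationally rigid varieties}, Math. Surveys Monogr. 190, Amer. Math. Soc., 2013.

\bibitem[Puk20]{Puk20} A.~Pukhlikov, \emph{Rationally connected rational double covers of primitive Fano varieties}, \'Epijournal G\'eom. Alg\'ebrique 4 (2020).

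\bibitem[Voi04]{Voi04} C.~Voisin, \emph{Intrinsic pseudo-volume forms and $K$-correspondences}, in The Fano Conference, Univ. Torino, 2004; arXiv:math/0212110.

\bibitem[Xu26]{Xu26} Z.~Xu, \emph{Free rational curves on singular Fano varieties}, arXiv:2611.30137.

\bibitem[Zhu26]{Zhu26} Y.~Zhu, \emph{On quasi-Albanese morphisms for log canonical Calabi--Yau pairs II}, arXiv:2610.32782.

\end{thebibliography}

\end{document}
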